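\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ui}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}
\title{Mirsky's inequality for normal matrices holds\\ up to an absolute constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
The eigenvalues of two normal matrices $A$ and $B$ can be paired so that their distances are weakly majorised by an absolute constant times the singular values of $A-B$. Thus the inequality conjectured by Mirsky, which is false with constant $1$, is true with a constant that depends neither on the dimension nor on the unitarily invariant norm.
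\end{abstract}

We write $\sigma_1(Y)\ge\sigma_2(Y)\ge\cdots$ for the singular values of a matrix $Y$, and $\|Y\|_1$, $\|Y\|_2$, $\|Y\|$ for its trace, Frobenius and operator norms. Our purpose is to prove the following.

\begin{theorem}\label{th:main}
There is an absolute constant $c$ such that the eigenvalues of any two normal $n\times n$ matrices $A$ and $B$ can be numbered so that
\[
\sum_{i\in I}|\lambda_i(A)-\lambda_i(B)|\le c\sum_{k=1}^{|I|}\sigma_k(A-B)
\qquad\text{for all }I\subseteq\{1,\ldots,n\}.
\]
\end{theorem}

By Fan's dominance theorem, this says that one numbering gives
\begin{equation}\label{eq:mirsky}
\ui{\operatorname{diag}(\lambda_i(A)-\lambda_i(B))}\le c\,\ui{A-B}
\end{equation}
for every unitarily invariant norm. For Hermitian matrices (\ref{eq:mirsky}) holds with $c=1$ by Lidskii's theorem, and in 1960 Mirsky \cite{M} conjectured the same for normal matrices. This is true for the Frobenius norm \cite{HW}, and for all norms when $A-B$ is normal \cite{B82}. Sunder \cite{S} showed that it is false in general, and Holbrook \cite{H} that it is false for the operator norm. Bhatia, Davis and McIntosh \cite{BDM} obtained $c=\pi/2$ for unitary matrices in all norms, and an absolute constant for normal matrices in the operator norm; see \cite{BDK,T} for numerical bounds and \cite[Chapters VI, VII]{B} for an account of the problem. In the trace norm, the weak type estimate of Caspers, Sukochev and Zanin \cite{CSZ} and Kantorovich duality give $c=O(\log n)$. We know of no published dimension-free bound for general normal matrices in a Schatten $p$-norm with $p\ne2,\infty$. Our constant is large and we have not computed it.

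The proof rests on a trace inequality for commutators with Lipschitz functions, Theorem \ref{th:comm}. It allows us to move eigenvalues while controlling both the largest and the total displacement. The sum of the $k$ largest displacements in one such move is bounded by a hook function $\min(S,kt)$, and a suitable sum of hooks is comparable to the concave function $k\mapsto\sum_{i\le k}\sigma_i(A-B)$. Decomposition into hooks is used for singular value inequalities in \cite{A}; our lacunary choice of hooks is standard in interpolation theory \cite{BK}.

Section \ref{sec:1} states the trace inequality and describes a commutator locally, at each place and scale. Section \ref{sec:2} proves the inequality, and Section \ref{sec:3} deduces Theorem \ref{th:main} from its statement alone. The letter $c$ denotes positive absolute constants that may change from line to line.

\section{A trace inequality and its localisation\label{sec:1}}

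Consider matrices over a finite index set in which each index has a position in $\C=\R^2$. Several indices may share a position. We write $x,y$ both for indices and for their positions, and put $\xi=x-y$. Functions of the position are identified with diagonal matrices, $N$ is the function $x\mapsto x$, and $m\circ Y$ has entries $m(x,y)Y_{xy}$. Let
\[
\var Y=\|[N,Y]\|_1+\|[N^*,Y]\|_1 .
\]

\begin{theorem}\label{th:comm}
If $f:\C\to\R$ is Lipschitz and $Y,Z$ are contractions, then
\[
|\tr Y[f,Z]|\le c\Lip(f)\,(\var Y+\var Z).
\]
\end{theorem}

When $Y$ and $Z$ are compressions of a discrete Hilbert transform, this is an estimate for Calder\'on's first commutator \cite{C}. The picture behind the proof is that, at most places and scales, a commutator resembles a direct sum of rank one kernels, each constant along a line, and $f$ is nearly affine on these lines. The deviations are measured by square functions in the manner of \cite{D,DS}.

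We may assume $\Lip(f)\le1$ and, by polarisation, $Y=Z^*$. Double the index set and put
\[
K=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix},\qquad
\Gamma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
T=\|[N,K]\|_1=\var Z .
\]
With $\delta f=f(x)-f(y)$, we have to show that
\begin{equation}\label{eq:goal}
\Big|\sum_{x,y}\Gamma_{xx}|K_{xy}|^2\,\delta f\Big|\le cT .
\end{equation}

A \emph{window} $Q$ is a half-open axis-parallel square with centre $z$ and side $31\ell$. It consists of $31^2$ \emph{cells} of side $\ell$. We integrate over all windows with the measure $dQ=\ell^{-2}dz\,d\ell$. Inside a window we always use the coordinate $(x-z)/\ell$ and replace $f$ by $(f-f(z))/\ell$. In these coordinates, $D_r$ is the closed disc of radius $r$ about $0$, and
\[
G=i\,1_Q[N,K]1_Q,\qquad \rho=|G|,\qquad\tilde\rho=|G^*|,\qquad \psi=\rho^{1/2},\qquad\tilde\psi=U_1\psi,
\]
where $G=U_1\rho$ is a polar decomposition with $U_1$ unitary. Thus $\|G\|\le c$, $G=\tilde\psi\psi$ and $\tilde\rho=\tilde\psi\tilde\psi^*$. Polar unitaries are always chosen as Borel functions of the matrix. Since $G_{xy}=i\xi K_{xy}$ and $(G^*)_{xy}=i\bar\xi K_{xy}$,
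\begin{equation}\label{eq:curl}
\bar\xi\circ G=\xi\circ G^* .
\end{equation}
We shall also use the following inequality, and its analogue for $\tilde\psi^*Y\tilde\psi$:
\begin{equation}\label{eq:heinz}
\|\psi Y\psi\|_2^2=\tr Y^*\rho Y\rho\le\|\rho Y\|_2\|Y\rho\|_2 .
\end{equation}

Fix a smooth $\chi\ge0$, supported in $D_1$ and positive on the closed central cell, whose integer translates sum to $1$. For bounded $k$ supported in $[0,2]$, $i\in\{0,1,2\}$ and $\epsilon\in\{0,1\}$, integration first in $z$ and then in $\ell$ gives
\begin{multline}\label{eq:avg}
\int\sum_{x,y}\Gamma_{xx}^\epsilon\,\chi(x)k(|\xi|)(\delta f)^i|G_{xy}|^2\,dQ\\
=\int_0^\infty k(r)r^i\,dr\ \sum_{\xi\ne0}\Gamma_{xx}^\epsilon|K_{xy}|^2(\delta f)^i|\xi|^{1-i},
\end{multline}
the last sum being in the original coordinates. In the same way $\int\|G\|_2^2\,dQ<\infty$. If the window $Q'$ has a fixed position relative to $Q$ and is $s$ times as large, then
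\begin{equation}\label{eq:child}
\int F(Q')\,dQ=s\int F(Q)\,dQ .
\end{equation}
Primes on $G$, $\rho$, $\psi$ refer to $Q'$.

Call a function $\alpha(Q)\ge0$ \emph{small} if $\int\alpha^2\,dQ\le cT$. The letter $\alpha$ always denotes a small function, which may change from line to line. A \emph{smooth} function of $x$ means a $C^\infty$ function of $\hat x=(x,f(x))\in\R^3$. It is \emph{planar} if it does not involve the third coordinate. We write $|g|_p$ for the $C^p$ norm on a fixed large ball.

The notation $Y\approx Y'$ means $\|Y-Y'\|_2\le\alpha$. If smooth functions or integer exponents $n$ occur, the bound is to be multiplied by their $C^{p_0}$ norms and by $(1+|n|)^{p_0}$, with $\alpha$ independent of them. Here $p_0$ is an absolute constant that may grow from line to line. The same convention applies to $O(\alpha^2)$. By \emph{separating variables} we mean expanding a smooth kernel in a Fourier series, with cutoffs. This costs a fixed number of derivatives and enlarges supports slightly.

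Divide $Q$ into $m^2$ equal squares. Let $E_m$ be the corresponding pinching and $U_m$ a block diagonal polar unitary of $E_mG$. A function $g$ that is H\"older continuous with exponent $1/3$ can be written as $\sum_{j\ge0}g_j$, where $g_j$ is constant on the squares for $m=2^j$ and $|g_j|\le c2^{-j/3}\|g\|_{C^{1/3}}$. Put $\Pi_n(g)=\sum_jg_jU_{2^j}^n$.

\begin{lemma}\label{l:pinch}
The quantity $\varepsilon_m=\|\tilde\psi-U_m\psi\|_2$ satisfies $\int\varepsilon_m^2\,dQ\le cT\log m$. With errors proportional to $\|g\|_{C^{1/3}}$,
\begin{equation}\label{eq:Pi}
\tilde\psi^*\Pi_n(g)\tilde\psi\approx\psi\Pi_n(g)\psi,\qquad\Pi_1(g)\rho\approx gG,\qquad\tilde\rho\,\Pi_1(g)\approx Gg .
\end{equation}
If $m$ is fixed and the window $Q'$, of relative size $s$, is a union of some of the $m^2$ squares, then there is a unitary $V$ with
\begin{equation}\label{eq:restrict}
1_{Q'}\psi\approx s^{1/2}\psi'V,\qquad 1_{Q'}\rho1_{Q'}\approx s\rho',\qquad1_{Q'}\tilde\rho1_{Q'}\approx s\tilde\rho' .
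\end{equation}
\end{lemma}

\begin{proof}
Expanding the square gives $\varepsilon_m^2=2\|G\|_1-2\|E_mG\|_1$. In the original coordinates let $\Phi(s)=s^{-2}\int\|1_S[N,K]1_S\|_1\,dz$, where $S$ is the square of side $s$ centred at $z$. The pinching inequality gives $0\le\Phi\le T$. Hence, by telescoping,
\[
\int\varepsilon_m^2\,dQ=2\cdot31^2\int_0^\infty\big(\Phi(s)-\Phi(s/m)\big)\frac{ds}s\le cT\log m .
\]
So $\sum_j2^{-j/3}\varepsilon_{2^j}$ is small, and (\ref{eq:Pi}) follows termwise because $g_j$ commutes with $U_{2^j}$.

Let $a=1_{Q'}\tilde\psi$ and $b=1_{Q'}\psi$, so that $ab^*=sG'$. The polar unitary $U'$ of $G'$ minimises $\|a-U'b\|_2$, so $d=(U'^*a-b)/2$ has $\|d\|_2\le\varepsilon_m$. Also $(b+d)(b+d)^*=s\rho'+dd^*$. The Powers--St{\o}rmer inequality $\|P^{1/2}-R^{1/2}\|_2^2\le\|P-R\|_1$ for $P,R\ge0$ \cite{PS} now gives $b+d\approx s^{1/2}\psi'V$. This and $a\approx U'b$ imply (\ref{eq:restrict}).
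\end{proof}

We next construct a unitary that records the direction of the lines. Let $P(x,y)=e^{-|\hat x-\hat y|}$. Let $X$ be the direct sum, over the cells, of polar unitaries of the diagonal blocks of $P^{31}\circ G$. We choose these to anticommute with $\Gamma$ and to depend only on the cell.

\begin{lemma}\label{l:X}
For smooth $g$ we have $Xg\rho\approx gG$ and $\tilde\rho gX\approx Gg$.
\end{lemma}

\begin{proof}
Put $e_t=e^{it\cdot\hat x}$ for $t\in\R^3$. Then $P\circ Y=\int e_tYe_t^*\,\omega(t)\,dt$, where $\omega(t)=\pi^{-2}(1+|t|^2)^{-2}$. Define $\Psi$ on vector-valued $L^2(\omega)$ by $\Psi v=\int e_t\psi v(t)\,\omega(t)\,dt$, and $\tilde\Psi$ likewise from $\tilde\psi$. Then $P\circ G=\tilde\Psi\Psi^*$ and $P\circ\rho=\Psi\Psi^*$. By (\ref{eq:Pi}) with $n=0$, and since $\int|t|^{2/3}\omega<\infty$, we have $|\tilde\Psi|^2\approx|\Psi|^2$. The Araki--Yamagami inequality $\||Y|-|Y'|\|_2\le\sqrt2\|Y-Y'\|_2$ \cite{AY}, applied to $|\tilde\Psi|\Psi^*$ and $|\Psi|\Psi^*$, gives
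\[
\big\||P\circ G|-P\circ\rho\big\|_2\le\sqrt2\,\big\|(|\tilde\Psi|-|\Psi|)|\Psi|\big\|_2\le\sqrt2\,\big\||\tilde\Psi|^2-|\Psi|^2\big\|_2 .
\]
The last step is an entrywise comparison in the two eigenbases. So $|P\circ G|\approx P\circ\rho$, and likewise $|P\circ G^*|\approx P\circ\tilde\rho$.

Factor $P\circ G=\tilde\psi_1\psi_1$ as we factored $G$, and let $\omega_1$ be the dilate of $\omega$ that represents $P^{30}$. Then
\[
\int\|e_t\tilde\psi_1-Xe_t\psi_1\|_2^2\,\omega_1(t)\,dt=2\|P\circ G\|_1-2\|E_{31}(P^{31}\circ G)\|_1 .
\]
The right side has $dQ$-integral at most $cT$, by the previous telescoping with the Schur multiplier $e^{-31|\hat x-\hat y|/s}$ inserted in $\Phi(s)$. Therefore
\[
\int\big\|Xe_t(P\circ\rho)-e_t(P\circ G)\big\|_2^2\,(1+|t|)^{-4}\,dt\le\alpha^2 .
\]
For each $y$, the function $\hat x\mapsto g(\hat x)e^{|\hat x-\hat y|}$, cut off outside a large ball, has norm at most $c|g|_2$ in the Sobolev space $H^2(\R^3)$. Integrate column $y$ of the matrix above against the Fourier transform of this function, apply Cauchy--Schwarz, and sum the squares over $y$. This gives $Xg\rho\approx gG$. The same argument with rows gives the second relation.
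\end{proof}

An entry $(X^iGX^j)_{xy}$ is unchanged when the window is shifted by whole cells, as long as $x$ and $y$ stay inside. Suppose a kernel $m(x,y)$ is summed against products of such entries and the result is integrated over $Q$. Split $m$ by the partition $\chi(x-e)$, $e\in\Z^2$, and shift the window by $e$ for each piece. This replaces $m$ by $\chi(x)\sum_em(x+e,y+e)$ without changing the integral. We call this \emph{sliding}. It is not affected by factors $\delta f$, and $\chi(y)$ may be used in place of $\chi(x)$.

\begin{lemma}\label{l:normal}
We have $\tilde\rho\approx\rho$.
\end{lemma}

\begin{proof}
Put $\Delta=\tilde\rho-\rho$ and $J=\int\|\Delta\|_2^2\,dQ<\infty$. In this proof an \emph{error} is a quantity $O(\alpha^2+\alpha\|\Delta\|_2)$. Let $G_{ij}=X^{-i}GX^{-j}$. By Lemma \ref{l:X}, $G_{10}\approx\rho$, $G_{01}\approx\tilde\rho$ and $G_{11}\approx G^*$. Put $n_{ij}(m)=\sum m(x,y)|(G_{ij})_{xy}|^2$. We first show that, for smooth symmetric $m$,
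\begin{equation}\label{eq:nij}
n_{10}+n_{01}=2n_{00}+O(\alpha^2),\qquad n_{11}=n_{00}+O(\alpha^2).
\end{equation}
Let $C_g=XgX^*-g$ and $F=G_{01}$. By Lemma \ref{l:X}, each of $C_gG$, $(X^*hX-h)G^*$, $F-F^*$, $C_gF$ and $FC_g$ is $\approx0$. So the right sides of
\begin{align*}
(n_{11}-n_{10}-n_{01}+n_{00})(g\otimes h)&=\tr C_gG(X^*hX-h)G^*,\\
(n_{10}-n_{00})(g\otimes h)+(n_{01}-n_{00})(h\otimes g)&=\tr C_g\big(FC_hF^*+Fh(F^*-F)\\
&\qquad\qquad+(F-F^*)hF\big)
\end{align*}
are $O(\alpha^2)$. Separating variables gives (\ref{eq:nij}).

Next, for smooth $v$ consider
\begin{align*}
L(v)&=\tr\,(Xv+\bar vX^*)G(vX+X^*\bar v)G^*\\
&=2\re\sum_{x,y}\Big(v(x)v(y)G_{xy}\overline{(G_{11})_{xy}}+v(x)\bar v(y)(G_{01})_{xy}\overline{(G_{10})_{xy}}\Big).
\end{align*}
Both $Y=Xv-\Pi_1(v)$ and $Y=vX-\Pi_1(v)$ satisfy $Y\rho\approx0\approx\tilde\rho Y$. By (\ref{eq:heinz}) and (\ref{eq:Pi}), $\|\tilde\psi^*Xv\tilde\psi-\psi vX\psi\|_2^2$ is therefore an error. Now $L(v)=\tr HH'$, where $H$ and $H'$ are twice the Hermitian parts of these two matrices, and $\tr HH'\ge-\frac14\|H-H'\|_2^2$. So $L(v)$ is bounded below by an error.

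Take a nonzero planar $u\ge0$, radial, radially nonincreasing and supported in $D_1$. Write $(u*u)(x)=\Theta(|x|)$ and $v=\frac12(u_{x_1}-iu_{x_2})$. Then
\[
\int v(x-w)v(y-w)\,dw=a(|\xi|)\,\bar\xi/\xi,\qquad\int v(x-w)\bar v(y-w)\,dw=b(|\xi|),
\]
where $4a=\Theta'/r-\Theta''$ and $4b=-\Theta'/r-\Theta''$. Fix $M$ and let $1/M\le s\le1$. Integrate $s^{-2}L(v((\cdot-w)/s))$ over $w$ in the central cell and over $Q$, and slide with the weight $\frac12(\chi(x)+\chi(y))$. By (\ref{eq:curl}), the identity $2\re z\bar w=|z|^2+|w|^2-|z-w|^2$ and (\ref{eq:nij}), the integrand becomes, up to an error,
\[
-\sum\chi(x)\Theta''(|\xi|/s)|G_{xy}|^2-\sum\chi(x)b(|\xi|/s)|\Delta_{xy}|^2 .
\]
The first sum integrates to zero by (\ref{eq:avg}). Hence
\[
\int\sum\chi(x)b(|\xi|/s)|\Delta_{xy}|^2\,dQ\le c_M(T+\sqrt{TJ}).
\]
Since $\Theta'\le0$ and $\Theta''(0)<0$, the integral $\int_0^rb$ is comparable to $\min(r,1)$. So $\int_{1/M}^1b(r/s)s^{-2}ds=r^{-1}\int_r^{Mr}b\ge c^{-1}\min(M,1/r)-c$, and
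\[
\int\sum\chi(x)\min(M,1/|\xi|)\,|\Delta_{xy}|^2\,dQ\le cJ+c_M(T+\sqrt{TJ}).
\]
For $1\le2^j\le M$, cut the central cell into $4^j$ windows $Q'$. The last integrand is at least $c^{-1}\sum_j2^j\sum_{Q'}\|1_{Q'}\Delta1_{Q'}\|_2^2$. By (\ref{eq:restrict}) and (\ref{eq:child}), each $j$ contributes at least $J/c-c_MT$ to the integral. Taking $M$ large gives $J\le cT$.
\end{proof}

Lemmas \ref{l:X} and \ref{l:normal} give $G\approx X\rho\approx\rho X$ and $Xg\rho h\approx gX\rho h\approx g\rho hX$ for smooth $g,h$. Hence, in a product of smooth functions, powers of $X$ and one factor $\rho$, $G$ or $G^*$, \emph{the powers of $X$ can be moved freely}, up to $\approx$.

Let $\zeta,\zeta'$ range over the unit circle. A \emph{symbol} is a smooth function $a(x,\zeta)=\sum_na_n(x)\zeta^{2n}$, even in $\zeta$. For symbols, and for smooth kernels $m=\sum_nm_n(x,y)\zeta^{2n}$, put $\Omega=X^2$ and
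\begin{gather*}
\Op(a)=\tfrac12\sum_n(a_n\Omega^n+\Omega^na_n),\qquad\rho[m]=\sum_nm_n\circ(\Omega^n\rho),\\
\nu(a)=\psi\Op(a)\psi,\qquad\tilde\nu(a)=\tilde\psi^*\Op(a)\tilde\psi .
\end{gather*}
On smooth kernels $m(x,y,\zeta,\zeta')$ that are even in $\zeta$ and in $\zeta'$, define linear forms $\Lambda_0,\Lambda_1$ by
\[
\Lambda_\epsilon[a\otimes b]=\tr\Gamma^\epsilon\Op(a)G\Op(b)G^*,\qquad a\otimes b=a(x,\zeta)b(y,\zeta').
\]
Then $\Lambda_0[a\otimes b]=\tr\tilde\nu(a)\nu(b)$. As $\Gamma$ commutes with $\tilde\rho$, also $|\Lambda_1[a\otimes b]|\le\|\tilde\nu(a)\|_2\|\nu(b)\|_2$. The \emph{aligned set} is the set where $\xi\in\R\zeta$ and, if $\zeta'$ is present, $\zeta'=\pm\zeta$.

\begin{lemma}\label{l:calc}
\textup{(i)} $\Op(a)\rho\Op(b)\approx\rho[a(x,\zeta)b(y,\zeta)]$, and $\rho[m]\approx0$ if $m$ vanishes on the aligned set.

\textup{(ii)} $\tilde\nu(a)\approx\nu(a)$.

\textup{(iii)} $\Lambda_\epsilon[m]=O(\alpha^2)$ if $m$ and its first derivatives vanish on the aligned set.
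\end{lemma}

\begin{proof}
(i) The first relation follows by moving powers of $X$. A kernel that vanishes on the aligned set is a smooth multiple of $\xi-\zeta^2\bar\xi$, and $\rho[\xi-\zeta^2\bar\xi]\approx X(\xi\circ G^*-\bar\xi\circ G)=0$.

(ii) The matrices $U_m\rho-\rho X$ and $\rho U_m-X\rho$ have Frobenius norm at most $c\varepsilon_m+\alpha$. So $Y=\Op(a)-\sum_n\Pi_{2n}(a_n)$ satisfies $Y\rho\approx0\approx\rho Y$. Now use (\ref{eq:heinz}), Lemma \ref{l:normal} and (\ref{eq:Pi}).

(iii) For the kernel $g(x)h(y)\zeta^{2n}\zeta'^{2n'}$, the value of $\Lambda_\epsilon$ is the mean of
\[
\tau(i,j)=\tr\Gamma^\epsilon(\Omega^{n-i}g\Omega^i)G(\Omega^jh\Omega^{n'-j})G^*
\]
over $i\in\{0,n\}$ and $j\in\{0,n'\}$. All second differences of $\tau$ are $O(\alpha^2)$. Indeed, by $\tr[\Omega,Y]Y'=-\tr Y[\Omega,Y']$, each is a sum of traces in which two distinct letters among $g,G,h,G^*$ are replaced by their commutators with $\Omega$. The commutators of $G$ and $G^*$ are $\approx0$. Those of $g$ and $h$ are $\approx0$ after multiplication by a neighbouring $G$ or $G^*$ and the intervening powers of $\Omega$. In every case the trace contains two disjoint factors that are $\approx0$.

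So $\tau$ is affine up to $O(\alpha^2)$, and we may average it over any distribution of $(i,j)$ with mean $(n/2,n'/2)$. By Taylor's formula and separation of variables, $m$ is a sum of kernels $dd'g(x)h(y)\zeta^{2n}\zeta'^{2n'}$ with $d,d'\in\{\zeta^2-\zeta'^2,\ \xi-\zeta^2\bar\xi\}$. Put the powers of $\Omega$ coming from $d$ next to $G$ and those coming from $d'$ next to $G^*$, or the other way round, each with probability $1/2$. Distribute the remaining powers as before. The result is an average of sums $\sum g(x)h(y)Y_{xy}Y'_{yx}$, where $Y\approx0\approx Y'$ as in (i).
\end{proof}

\section{Proof of Theorem \ref{th:comm}\label{sec:2}}

Write $\partial=\zeta\cdot\nabla$ for the derivative of a planar function in the direction $\zeta$. Let $\gamma$ be a random isometry of the plane, with linear part uniform in $O(2)$ and translation part uniform in the $21^2$ central cells. It acts on pairs $(x,\zeta)$, and we put $h_\gamma=h\circ\gamma^{-1}$.

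Let $h$ be a real planar symbol supported in $D_1$, and let $k(r)$ be the mean over $\zeta$ of $\int h(x+r\zeta,\zeta)h(x,\zeta)\,dx$. Sliding turns $21^2\,\E\,h_\gamma\otimes h_\gamma$ into $\chi(x)\mathbf k(\xi,\zeta,\zeta')$, where $\mathbf k$ is $O(2)$-invariant and equals $k(|\xi|)$ on the aligned set. Reflection in $\R\zeta$ reverses both directions normal to that set, so $\mathbf k-k(|\xi|)$ vanishes there to second order. Lemma \ref{l:calc}(iii) and (\ref{eq:avg}) give
\begin{multline}\label{eq:planch}
21^2\int\E\,\Lambda_\epsilon[(\delta f)^i\,h_\gamma\otimes h_\gamma]\,dQ\\
=\int_0^\infty k(r)r^i\,dr\sum_{\xi\ne0}\Gamma_{xx}^\epsilon|K_{xy}|^2(\delta f)^i|\xi|^{1-i}+O(T|h|_{p_0}^2).
\end{multline}
If $h=\partial^ju$, then $k=(-1)^jk_u^{(2j)}$, where the even function $k_u$ is formed from $u$ in the same way. So $\int_0^\infty k=0$ for $j=1,2$. For $j=2$ we also have
\begin{equation}\label{eq:moments}
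\int_0^\infty k(r)r^2\,dr=0,\qquad\int_0^\infty k(r)r\,dr=k_u''(0)<0\quad(u\ne0).
\end{equation}
We shall use (\ref{eq:planch}) with $i=0$, then $i=2$, and finally $i=1$.

\begin{lemma}\label{l:unif}
If $u(x,\zeta)$ is planar, odd in $\zeta$ and supported in $D_{10}$, then $\nu(\partial u)\approx0$.
\end{lemma}

\begin{proof}
For a real symbol $a$, Lemma \ref{l:calc}(ii) gives
\begin{equation}\label{eq:pos}
\|\nu(a)\|_2^2\le2\Lambda_0[a\otimes a]+O(\alpha^2).
\end{equation}
So, if $u$ is supported in $D_1$, (\ref{eq:planch}) with $i=0$ yields
\begin{equation}\label{eq:sq1}
\int\E\|\nu(\partial u_\gamma)\|_2^2\,dQ\le cT|u|_{p_0}^2 .
\end{equation}
Fix a real planar $u_0(x)$ supported in $D_1$ and equal to $1$ on $D_{1/2}$. Let $u_t$ run over the real and imaginary parts of $u_0(x)e^{i(t_1x_1+t_2x_2)}\zeta^{t_3}$, $t\in\Z^3$. A general $u$ supported in $D_{10}$ is an average of functions supported in the discs $\gamma D_{1/2}$. Expanding these gives $u=\E\sum_tc_t(\gamma)(u_t)_\gamma$ with $|c_t|\le c_p|u|_p(1+|t|)^{-p}$. Only odd $t_3$ occur if $u$ is odd in $\zeta$, and only $t_3=0$ if $u$ is independent of $\zeta$. Thus, for any continuous seminorm $\mathcal N$,
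\begin{equation}\label{eq:basis}
\mathcal N(u)^2\le c_p|u|_p^2\sum_t(1+|t|)^{4-2p}\,\E\,\mathcal N((u_t)_\gamma)^2 .
\end{equation}
Take $\mathcal N(u)=\|\nu(\partial u)\|_2$ and $p$ large, and use (\ref{eq:sq1}).
\end{proof}

Equivalently, $\nu(a)\approx0$ for each planar symbol $a$ supported in $D_{10}$ whose \emph{line integrals} $a^\#(x,\zeta)=\int a(x+r\zeta,\zeta)\,dr$ vanish.

Fix a planar radial $\phi\ge0$, supported in $D_{10}$ and positive on $D_9$, with $\phi^\#=1$ on all lines that meet $D_9$. By Abel's inversion formula one can take $\phi(x)=-\pi^{-1}\int_{|x|}^\infty F'(s)(s^2-|x|^2)^{-1/2}ds$, where $F$ decreases smoothly from $1$ on $[0,9]$ to $0$ on $[10,\infty)$. For a contraction $W$ put
\[
\|Y\|_W=\|W\psi Y\psi\|_2,\qquad\eta=\|\phi\|_W .
\]
For a large odd integer $M$, the \emph{children} of $Q$ are the windows of relative size $1/M$ centred at the points $e/M\in D_8$, $e\in\Z^2$. To a child we attach $W'=VWV^*$, with $V$ from (\ref{eq:restrict}), and the corresponding $\eta'$. By (\ref{eq:child}),
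\begin{equation}\label{eq:children}
\int\sum_{Q'}F(Q')\,dQ\le cM\int F(Q)\,dQ\qquad(F\ge0).
\end{equation}

\begin{lemma}\label{l:rough}
Uniformly in $W$, and in all $1$-Lipschitz $g$ supported in $D_7$,
\[
\sum_{Q'}\eta'^2\le cM\eta^2+c_M\alpha^2,\qquad\|g\Omega^n\|_W\le c\eta+(1+|n|)^{p_0}\alpha .
\]
\end{lemma}

\begin{proof}
We have $\|Y\|_W^2=\tr\Xi Y\rho Y^*$, where $\Xi=\psi W^*W\psi$ satisfies
\[
\|\phi^{1/2}\Xi\phi^{1/2}\|_2=\|W\nu(\phi)W^*\|_2\le\eta .
\]
Let $g_1(x),\ldots,g_l(x)$ be real, planar and supported in $D_9$, with $\sum_i(g_i^\#)^2\le a$, where $a\ge1$. Lemma \ref{l:unif} and (\ref{eq:heinz}) give $\nu(g_i)\approx\nu(\phi g_i^\#)\approx\psi\phi\Op(g_i^\#)\psi$. Adjoin the symbol $g_0^\#=(2a-\sum_{i\ge1}(g_i^\#)^2)^{1/2}$. Then $\sum_{i\ge0}g_i^\#(x,\zeta)g_i^\#(y,\zeta)=2a$ on the aligned set. By Lemma \ref{l:calc}(i), $\sum_{i\ge0}\|\phi\Op(g_i^\#)\|_W^2=2a\eta^2+O(\alpha\eta)$. Hence
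\begin{equation}\label{eq:family}
\sum_{i\ge1}\|g_i\|_W^2\le ca\eta^2+C\alpha^2,
\end{equation}
where $C$ depends on $a$, $l$ and the $|g_i|_{p_0}$. The functions $M\phi(Mx-e)$ have bounded line integrals, and a line meets at most $cM$ of their supports. So (\ref{eq:family}) and (\ref{eq:restrict}) give the first inequality.

For the second we may take $n=0$, since $\Omega^n\rho\,\Omega^{-n}\approx\rho$. Let $F(Q)$ be the least nonnegative number with $\|g\|_W\le L\eta+F(Q)$ for all $W$ and $g$, where $L$ is to be chosen. Then $F\le c\|G\|_2$, so $\int F^2dQ<\infty$. Let $g_*$ be a mollification of $g$ at scale $1/M$. By (\ref{eq:family}), $\|g_*\|_W\le c\eta+c_M\alpha$. Each function $M(g-g_*)\chi(Mx-e)$ is $c$-Lipschitz in the coordinates of the corresponding child. By (\ref{eq:restrict}), Cauchy--Schwarz and the first inequality,
\begin{align*}
\|g\|_W&\le c\eta+c_M\alpha+cM^{-2}\sum_{Q'}\big(L\eta'+F(Q')\big)\\
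&\le c(1+LM^{-1/2})\eta+c_{L,M}\alpha+cM^{-1}\Big(\sum_{Q'}F(Q')^2\Big)^{1/2}.
\end{align*}
For large $L$ and $M$ the coefficient of $\eta$ is at most $L$. Then (\ref{eq:children}) gives $\int F^2\le c_{L,M}T+cM^{-1}\int F^2$, so $F$ is small.
\end{proof}

Let $p$ be a large integer, to be fixed later; $p_0$ will not depend on it. Define
\[
\beta(Q)=\sup\big\{\|\nu(f\partial^2u)\|_2:\ u=u(x)\text{ planar, supported in }D_{10},\ |u|_p\le1\big\}
\]
and $T_*=T+\int\beta^2\,dQ$. This is finite, as $\beta\le c\|G\|_2$. The next lemma expresses that $f^2$ is nearly quadratic wherever $f$ is nearly affine. We write $\zeta=(\zeta_1,\zeta_2)$.

\begin{lemma}\label{l:square}
There is a function $\beta_*(Q)$ with $\int\beta_*^2\,dQ\le c_pT_*$ such that, for planar $u(x)$ supported in $D_4$ and $j=1,2$,
\[
\|\nu(f^2\zeta_j\partial^3u)\|_2\le\beta_*|u|_{p+p_0}.
\]
\end{lemma}

\begin{proof}
Let $W$ be a Hermitian contraction, and now put $\Xi=\psi W\psi$. Again $\|\phi^{1/2}\Xi\phi^{1/2}\|_2\le\eta$. Call a number \emph{negligible} if it is $O((\eta+\alpha)(\alpha+\beta))$, with a constant that may depend on $p$ and $M$. Thus $\tr\Xi Y$ is negligible if $Y\approx0$ and $Y$ is supported in $D_9\times D_9$.

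Let $g$ be $c$-Lipschitz and supported in $D_7$. Let $m(x,y,\zeta)$ be planar, supported in $D_7\times D_7$, bounded in $C^{p+p_0}$ and of the appropriate parity. Then
\begin{equation}\label{eq:rule}
\tr\Xi g\rho[\partial_ym]\quad\text{and}\quad\tr\Xi g\rho[f(y)\partial_y^2m]\quad\text{are negligible.}
\end{equation}
Indeed, separating variables reduces them to terms $\tr(W\psi g_1\Omega^n\psi)\nu(b)$, with $g_1$ Lipschitz and $b=\zeta\partial v$ or $b=f\partial^2v$ for a planar $v(y)$. Lemma \ref{l:rough} bounds the first factor, and Lemma \ref{l:unif} or the definition of $\beta$ bounds the second. By taking adjoints, (\ref{eq:rule}) also holds with the roles of $x$ and $y$ exchanged.

Fix an even $C^\infty$ function $\varphi$ on $\R$, of integral $1$ and supported in $\frac12\le|r|\le1$. Put $\varphi_n(\xi)=(\xi/\bar\xi)^n\varphi(|\xi|)$. We claim that for each $\varepsilon\in(0,1)$ there is $F(Q)\ge0$, with $\int F\,dQ\le c_{p,\varepsilon}T_*$, such that
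\begin{equation}\label{eq:resid}
\big|\tr\Xi g\big((\delta f\,\varphi_n)\circ\rho\big)\big|\le\varepsilon\eta^2+F(Q)
\end{equation}
for all $W$, all $|n|\le2$ and all $1$-Lipschitz $g$ supported in $D_4$.

Take $F$ minimal; then $F\le c\|G\|_2^2$ is integrable. There is an even $\Theta$, supported in $[-1,1]$, with $\Theta''(r)=\varphi(r)-M\varphi(Mr)$. On the aligned set, $\varphi_n(\xi)-M\varphi_n(M\xi)=\zeta^{2n}\partial_y^2\Theta(|\xi|)$. By Lemma \ref{l:calc}(i) and (\ref{eq:rule}), we may replace $\varphi_n(\xi)$ by $M\varphi_n(M\xi)$ at negligible cost. Split $g$ by the partition $\chi(Mx-e)$. After separating variables, each piece is a sum of terms $\tr W(\psi g_1\psi)(\psi g_2\psi)$, with $g_1,g_2$ Lipschitz and supported in one child. By (\ref{eq:restrict}) and Lemma \ref{l:rough}, such a term differs negligibly from $M^{-2}\tr W'(\psi'g_1\psi')(\psi'g_2\psi')$. Since $M\delta f$ is the $\delta f$ of the child, the left side of (\ref{eq:resid}) is at most
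\[
c_{p,M}(\eta+\alpha)(\alpha+\beta)+cM^{-2}\sum_{Q'}\big(\varepsilon\eta'^2+F(Q')\big).
\]
For large $M$, Lemma \ref{l:rough} now gives $F\le c_{p,M,\varepsilon}(\alpha^2+\beta^2)+cM^{-2}\sum F(Q')$. The claim follows from (\ref{eq:children}).

Now let $u$ be real with $|u|_{p+p_0}\le1$, and put $h=\zeta_j\partial^3u$ and $H=\nu(f^2h)$. As $X$ is block diagonal, $\Op(f^2h)$ is supported in $D_6\times D_6$, so $\pm H\le c\nu(\phi)$. Hence $W=c^{-1}\int_0^\infty e^{-s\nu(\phi)}He^{-s\nu(\phi)}ds$ is a Hermitian contraction with $W\nu(\phi)+\nu(\phi)W=H/c$. Consequently
\[
\eta\le c\|H\|_2,\qquad\|H\|_2^2\le c\,|\tr WH\nu(\phi)| .
\]
Let $\theta(x,\zeta)$ be a smooth function of the distance from $0$ to the line $x+\R\zeta$, equal to $1$ up to $4$ and to $0$ beyond $9/2$. Put $\phi_0=\theta\,\varphi(x\cdot\zeta)$. Since $\theta\phi-\phi_0$ has zero line integrals,
\[
\nu(\phi)\approx\nu(\phi_0)+\psi\Op(1-\theta)\phi\psi .
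\]
Also $\|WH\|_2\le c(\eta+\alpha)$ by Lemma \ref{l:rough}, and $\Op(f^2h)\rho\Op(1-\theta)\approx0$ by Lemma \ref{l:calc}(i). So $\tr WH\nu(\phi)$ differs negligibly from $\tr\Xi\rho[f(x)^2h(x,\zeta)\phi_0(y,\zeta)]$. On the aligned set, where $h(x,\zeta)\neq0$, we have
\[
\phi_0(y,\zeta)-\varphi(|\xi|)=\partial_y\Big(\theta(y,\zeta)\int_{-\infty}^{y\cdot\zeta}\big(\varphi(r)-\varphi(r-x\cdot\zeta)\big)\,dr\Big),
\]
and the bracket is supported in $y\in D_7$. By (\ref{eq:rule}) we may replace $\phi_0$ by $\varphi(|\xi|)$. The kernel is then
\[
f(x)f(y)\,\zeta_j(\partial_x+\partial_y)^3\big(u(x)\varphi(|\xi|)\big)+f(x)h(x,\zeta)\,\delta f\,\varphi(|\xi|).
\]
Each monomial of $(\partial_x+\partial_y)^3$ contains $\partial_x^2$ or $\partial_y^2$, so the first term contributes negligibly. In the second, $h$ involves only $\zeta^{2n}$ with $|n|\le2$, and $\zeta^{2n}\varphi=\varphi_n$ on the aligned set, so (\ref{eq:resid}) applies. Altogether
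\[
\|H\|_2^2\le c_p(\|H\|_2+\alpha)(\alpha+\beta)+c\varepsilon\|H\|_2^2+cF .
\]
Taking $\varepsilon$ small proves the lemma.
\end{proof}

We can now show that $\beta$ is small. Let $u=u_t$ with $t_3=0$, and $h=\partial^2u$. By (\ref{eq:planch}) with $i=2$, together with (\ref{eq:moments}) and (\ref{eq:pos}),
\begin{equation}\label{eq:sq2}
\int\E\|\nu(fh_\gamma)\|_2^2\,dQ\le\int\E\big(\Lambda_0[f^2h_\gamma\otimes h_\gamma]+\Lambda_0[h_\gamma\otimes f^2h_\gamma]\big)\,dQ+cT|u|_{p_0}^2 .
\end{equation}
We estimate the first term on the right; the second is symmetric. Here $\partial_x=\zeta\cdot\nabla_x$ and $\partial_y=\zeta'\cdot\nabla_y$.

The kernel is $f(x)^2\partial_x^2\partial_ym$, where $m=\E\,u_\gamma\otimes\partial u_\gamma$. Slide $m$, using the partition $\chi(y-e)$. Shifting the window changes $f$ by a bounded constant. This produces extra terms $\Lambda_0[(af(x)+b)\partial_x^2\partial_ym_e]$, with $a,b$ bounded and $m_e$ supported in $D_3\times D_1$. By separation of variables and Lemmas \ref{l:calc}(ii) and \ref{l:unif}, they are at most $c_p(1+|t|)^{p+p_0}\alpha(\alpha+\beta)$.

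After sliding, $m$ has become $\chi(y)\partial_y\Theta(|\xi|)$, with $\Theta$ even and supported in $[-2,2]$. The function
\[
\big(\partial_y+(\zeta\cdot\zeta')\partial_x\big)\Theta(|\xi|)=-(\zeta\wedge\zeta')(\zeta\wedge\xi)\,\Theta'(|\xi|)/|\xi|
\]
vanishes to second order on the aligned set, and $\partial_x,\partial_y$ are tangent to that set. By Lemma \ref{l:calc}(iii) we may therefore replace the kernel by
\[
-\sum_{j=1,2}f(x)^2\,\zeta_j\partial_x^3\ \zeta'_j\partial_y\big(\chi(y)\Theta(|\xi|)\big).
\]
By Lemmas \ref{l:calc}(ii), \ref{l:unif} and \ref{l:square}, this contributes at most $c_p(1+|t|)^{p+p_0}\alpha(\alpha+\beta_*)$. So (\ref{eq:sq2}) gives
\begin{equation}\label{eq:sq3}
\int\E\|\nu(f\partial^2(u_t)_\gamma)\|_2^2\,dQ\le c_p(1+|t|)^{p+p_0}\sqrt{TT_*}.
\end{equation}
Fix $p>p_0+7$. Then (\ref{eq:basis}) and (\ref{eq:sq3}) give $T_*\le T+c\sqrt{TT_*}$, that is, $T_*\le cT$.

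Finally, apply (\ref{eq:planch}) with $i=\epsilon=1$ and $h=\partial^2u_0$. The kernel on the left is $fh_\gamma\otimes h_\gamma-h_\gamma\otimes fh_\gamma$. By Cauchy--Schwarz, Lemma \ref{l:calc}(ii), (\ref{eq:sq1}) and (\ref{eq:sq3}), the left side is $O(T)$. By (\ref{eq:moments}), the main term on the right is a fixed nonzero multiple of the sum in (\ref{eq:goal}). This proves Theorem \ref{th:comm}.\qed

\section{Proof of Theorem \ref{th:main}\label{sec:3}}

Assume $A\ne B$. Let $\mu_A,\mu_B$ be the counting measures of the eigenvalues. A \emph{transport} of reach $r$ and cost $s$ between two measures is a coupling supported on $|x-y|\le r$ for which the integral of $|x-y|$ is at most $s$. Reaches and costs add when transports are composed.

Let $S(k)=\sum_{i\le k}\sigma_i(A-B)$, interpolated linearly and constant for $k\ge n$. Start from $k_0=1$, and write $S_j=S(k_j)$ and $t_j=S_j/k_j$. As long as $S(n)\ge2S_j$, let $k_{j+1}$ be the least real $k$ with $S(k)\ge2S_j$ and $S(k)/k\le t_j/2$. Let $k_J$ be the last term, and put $S_{J+1}=S(n)$. Then
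\begin{equation}\label{eq:hooks}
\sum_{j=0}^J\min(S_{j+1},kt_j)\le6S(k)\qquad(k\ge1).
\end{equation}
To see this, let $k_i$ be the last term not exceeding $k$. The terms with $j<i$ sum to at most $2S_i\le2S(k)$, and those with $j>i$ to at most $2kt_{i+1}\le2S(k)$. The term $j=i$ is at most $2S(k)$, because $S_{i+1}\le2S_i$ or $t_i=2t_{i+1}$.

We shall construct measures $\mu_B=\mu_0,\mu_1,\ldots,\mu_{J+1}=\mu_A$, each a sum of $n$ unit masses, such that
\begin{equation}\label{eq:steps}
\mu_j\text{ can be transported to }\mu_{j+1}\text{ with reach }ct_j\text{ and cost }cS_{j+1}.
\end{equation}
By Birkhoff's theorem each of these transports can be taken to be a bijection. In step $j$, any $k$ points then travel a total distance of at most $c\min(S_{j+1},kt_j)$. So (\ref{eq:hooks}) and (\ref{eq:steps}) imply the theorem.

\medskip
Put $N=A\oplus B$ and $\Gamma=1\oplus(-1)$, and let $U$ exchange the two summands. We work in orthonormal eigenbases of $A$ and $B$, so the positions are the eigenvalues. The singular values of $[N,U]$ are those of $A-B$, each repeated twice.

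Fix a real, smooth, positive definite function $\kappa$ on the plane, supported in the unit disc, with $\kappa(0)=1$. Let $Y^{(r)}=\kappa(\xi/r)\circ Y$. This is an average of the conjugates $e^{it\cdot x}Ye^{-it\cdot x}$. So it does not increase any unitarily invariant norm of $Y$ or of $[N,Y]$, and for Hermitian $Y$ the same Fourier representation gives
\begin{equation}\label{eq:smooth}
\ui{Y-Y^{(r)}}\le cr^{-1}\ui{[N,Y]},\qquad\|[N,Y^{(r)}]\|\le cr\|Y\| .
\end{equation}

Put $K_j=U^{(c_1t_j)}$ for $j\le J$, and $K_{J+1}=0$. These are Hermitian contractions that anticommute with $\Gamma$. If $c_1$ is large, (\ref{eq:smooth}) for a Ky Fan norm gives $\sigma_{\lceil k_j\rceil}(U-K_j)\le\frac12$. So $K_j$ has fewer than $k_j$ eigenvalues in $(-\frac12,\frac12)$. Likewise, for $j<J$, a matrix $K$ on the segment $[K_j,K_{j+1}]$ has fewer than $k_{j+1}$ such eigenvalues.

Fix a smooth odd real function $\theta$ equal to $1$ on $[\frac12,\infty)$. As in the usual construction of an index projection, put
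\[
\Sigma(K)=\Gamma e^{i\pi\theta(K)}=V^*\Gamma V,\qquad V=e^{i\pi\theta(K)/2}.
\]
This is a Hermitian unitary, with $\Sigma(K_0)=-\Gamma$ and $\Sigma(0)=\Gamma$. The rank of $\Sigma(K)+\Gamma$ is at most the number of eigenvalues of $K$ in $(-\frac12,\frac12)$. For a fixed smooth $F$, Fourier inversion gives $\ui{[N,F(K)]}\le c\ui{[N,K]}$ and $\|F(K)-F(K')\|\le c\|K-K'\|$. Combining this with the rank bounds, we obtain for $0\le j\le J$ and $K\in[K_j,K_{j+1}]$
\begin{equation}\label{eq:var}
\var\Sigma(K)\le cS_{j+1},\qquad\var\Sigma(K_j)\le cS_j,\qquad\|[N,V^{\pm1}]\|\le ct_j .
\end{equation}
Let $\varepsilon=1/100$ and $r_j=c_2t_j$. By (\ref{eq:smooth}) and (\ref{eq:var}) we can take $c_2\ge c_1$ so large that $\|\Sigma(K)^{(r_j)}-\Sigma(K)\|\le\varepsilon^2$ for all these $K$.

Call $H$ \emph{admissible at level $j$} if, for some $K\in[K_j,K_{j+1}]$ and $r\le r_j$, it is a pinching of $\Sigma(K)^{(r)}$ along a partition of the indices (possibly trivial), and $\|H-\Sigma(K)\|\le1/10$. Let $P_H$ be its positive spectral projection, which has rank $n$. Let $\mu_H$ be the measure to which each index $x$ contributes the mass $(P_H)_{xx}$ at its position.

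\begin{lemma}\label{l:transport}
If $H,H'$ are admissible at level $j$ and $\|H-H'\|\le\frac14$, then $\mu_H$ can be transported to $\mu_{H'}$ with reach $ct_j$ and cost $c(\var H+\var H')$.
\end{lemma}

\begin{proof}
Tile the plane by squares $q$ of side $r_j$. Let $3q$ be the union of $q$ and its eight neighbours, and $Y_{qq'}=1_qY1_{q'}$. We begin with two local bounds, valid for every admissible $H$:
\begin{equation}\label{eq:capacity}
\|1_q(H-\Gamma)\|_1\le4\mu_A(3q),\qquad\mu_H(\hat q)\ge\tfrac12\mu_A(3q).
\end{equation}
Here $\hat q$ is the square concentric with $q$ of side $c_3r_j$, with $c_3$ large. For the first bound, note that $K$ only connects an index of $A$ with an index of $B$ within distance $r_j$. So $1_qK$ has rank at most $2\mu_A(3q)$. The same holds for $1_q(\Sigma(K)-\Gamma)$, because $e^{i\pi\theta}-1$ vanishes at $0$. Smoothing and pinching do not increase the trace norm of this matrix.

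For the second bound, let $v$ be a unit vector supported on the indices of $A$ in $3q$, and $w=V^*v$. Commuting $V^*$ with a smooth cutoff and using (\ref{eq:var}) gives $\|(1-1_{\hat q})w\|\le1/10$. Also $\|(1-P_H)w\|\le\|(1-H)w\|\le1/10$, as $\Sigma(K)w=w$. So $\|1_{\hat q}P_Hw\|\ge4/5$ on the unit sphere of a space of dimension $\mu_A(3q)$. Since $\mu_H(\hat q)=\|1_{\hat q}P_H\|_2^2$, the bound follows.

Let $H_s=H+s(H'-H)$ and $R=(z-H_s)^{-1}$. The derivative of the positive spectral projection of $H_s$ is $[H_s,Y_s]$, where
\[
Y_s=\frac1{2\pi i}\oint_{|z-1|=1}R\,(H'-H)\,R^2\,dz .
\]
We have $\|Y_s\|\le c$ and $\var Y_s\le c(\var H+\var H')$. The identity $R=(z-\Gamma)^{-1}(1+(H_s-\Gamma)R)$ and (\ref{eq:capacity}) give $\|1_qY_s\|_1\le c\mu_A(3q)$. For any real function $f$,
\[
\mu_{H'}(f)-\mu_H(f)=\int_0^1\sum_q\sum_{q'\subset3q}\tr\,(Y_s)_{qq'}\big[f,(H_s)_{q'q}\big]\,ds .
\]
Apply Theorem \ref{th:comm} to each term. We obtain
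\begin{equation}\label{eq:flow}
\mu_{H'}(f)-\mu_H(f)\le\sum_qw_q\Lip(f|_{3q}),
\end{equation}
with weights $w_q\ge0$ independent of $f$. The pinching inequality, applied to each of the nine block diagonals, gives $\sum w_q\le c(\var H+\var H')$. For each block that occurs, $\var$ is at most $cr_j$ times the trace norm, so also $w_q\le cr_j\mu_A(3q)$.

Let $L=c_4r_j$ be at least twice the diameter of $\hat q$. Suppose that $a$ and $b$ are functions on the supports of $\mu_H$ and $\mu_{H'}$, with $b(y)-a(x)\le|x-y|$ whenever $|x-y|\le3L$. By linear programming duality it suffices to prove $\mu_{H'}(b)-\mu_H(a)\le4\sum w_q$. We use an averaged Hopf--Lax formula:
\[
u_s(z)=\min\Big(\max b,\ \min_{|x-z|\le s}\big(a(x)+|x-z|\big)\Big),\qquad f=\frac1L\int_L^{2L}u_s\,ds .
\]
Then $u_s$ is nonincreasing in $s$, $u_0\le a$, $u_{3L}\ge b$, and $u_{s+|z-z'|}(z')\le u_s(z)+|z-z'|$. In particular $a-f\ge0$ and $f-b\ge0$. If $x,y\in\hat q$ belong to the respective supports, then for distinct $z,z'\in\hat q$,
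\[
\frac{f(z')-f(z)}{|z'-z|}\le1+\frac{u_{L/2}(z)-u_{2L}(z)}L\le2+\frac{a(x)-b(y)}L .
\]
As $f(x)-f(y)\le\frac L2\Lip(f|_{\hat q})$, it follows that
\[
\Lip(f|_{\hat q})\le4+\frac2L\big((a-f)(x)+(f-b)(y)\big).
\]
Average over $x$ and $y$, multiply by $w_q$ and sum. By (\ref{eq:capacity}), (\ref{eq:flow}) and the bounded overlap of the $\hat q$,
\[
\mu_{H'}(f)-\mu_H(f)\le4\sum_qw_q+\frac{cr_j}L\big(\mu_H(a-f)+\mu_{H'}(f-b)\big).
\]
For $c_4\ge c$ this gives the required inequality.
\end{proof}

Put $H_j=\Sigma(K_j)^{(r_j)}$ for $j\le J$, and $H_{J+1}=\Gamma$. Then $\mu_{H_0}=\mu_B$ and $\mu_{H_{J+1}}=\mu_A$. We can pass from $H_j$ to $H_{j+1}$ in a bounded number of steps to which Lemma \ref{l:transport} applies: go through $\Sigma(K)^{(r_j)}$ for equally spaced $K\in[K_j,K_{j+1}]$, and then to $H_{j+1}$. By (\ref{eq:var}), the measures $\mu_{H_j}$ satisfy (\ref{eq:steps}). It remains to round them. We show that, for $1\le j\le J$, $\mu_{H_j}$ can be transported to a sum of unit masses with reach $cr_j$ and cost $cS_j$.

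Write $H=H_j$, so that $\|H+\Gamma\|_1\le2k_j$ and $\|H+\Gamma\|_2^2\le4k_j$. Join two neighbouring squares $q\ne q'$ by an edge if $\|H_{qq'}\|\ge\varepsilon$. There are at most $ck_j$ edges. Let $H'$ be the pinching of $H$ along the connected components of this graph. Then $\|H-H'\|\le8\varepsilon$, so $H'$ is admissible. Lemma \ref{l:transport} moves $\mu_H$ to $\mu'=\mu_{H'}$ with the allowed reach and cost. The measure $\mu'$ has three properties.

First, each component has integer mass, since $P_{H'}$ is block diagonal. Second, the total variation of $\mu'-\mu_B$ is at most $\|P_{H'}-P_{-\Gamma}\|_1\le c\|H'+\Gamma\|_1\le ck_j$, by the resolvent formula. Third, $\mu'(q\cup q')\ge\varepsilon/4$ for every edge $qq'$. Indeed, since $H+1\ge0$, one of the two squares supports a unit vector $v$ with
\[
\langle v,(H'+1)v\rangle=\langle v,(H+1)v\rangle\ge\varepsilon .
\]
Moreover $\|H'v\|^2\ge\|Hv\|^2-8\varepsilon^2\ge1-10\varepsilon^2$. As $H'+1\le2P_{H'}+1-H'^2$, we get $2\langle v,P_{H'}v\rangle\ge\varepsilon-10\varepsilon^2$.

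Consider a component with more than one square. In each of its squares $q$, select an amount of mass between $\min(\mu'(q),1)$ and $2$ that leaves an integer amount behind. Walk around a spanning tree, traversing each edge twice, and share the selected mass of each square equally among the visits to it. Any two consecutive visits receive at least $\varepsilon/32$. The total is an integer, so we can cut it into consecutive portions of mass $1$. Each portion spans a bounded number of visits, and we move it to one of its points. Over all components, this moves mass at most $ck_j$ by distances at most $cr_j$.

Every square now has integer mass, and the measure is still within $ck_j$ of $\mu_B$ in total variation. In each square, add unit masses to $\mu_B$, or remove them, until the masses agree. Call the result $\mu_j$. We reach it by moving mass at most $ck_j$ within the squares. Since $r_jk_j=c_2S_j$, these two moves have reach $cr_j$ and cost $cS_j$. This establishes (\ref{eq:steps}), and with it Theorem \ref{th:main}.\qed

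\begin{thebibliography}{99}
\bibitem{AY} H.~Araki and S.~Yamagami, ``An inequality for Hilbert--Schmidt norm'', Comm.\ Math.\ Phys.\ \textbf{81}, 89--96 (1981).
\bibitem{A} K.M.R.~Audenaert, ``A generalisation of Mirsky's singular value inequalities'', arXiv eprint (2014).
\bibitem{B82} R.~Bhatia, ``Analysis of spectral variation and some inequalities'', Trans.\ Amer.\ Math.\ Soc.\ \textbf{272}, 323--331 (1982).
\bibitem{B} R.~Bhatia, \textit{Matrix Analysis}, Springer, New York (1997).
\bibitem{BDK} R.~Bhatia, C.~Davis and P.~Koosis, ``An extremal problem in Fourier analysis with applications to operator theory'', J.\ Funct.\ Anal.\ \textbf{82}, 138--150 (1989).
\bibitem{BDM} R.~Bhatia, C.~Davis and A.~McIntosh, ``Perturbation of spectral subspaces and solution of linear operator equations'', Linear Algebra Appl.\ \textbf{52/53}, 45--67 (1983).
\bibitem{BK} Yu.A.~Brudnyi and N.Ya.~Krugljak, \textit{Interpolation Functors and Interpolation Spaces I}, North-Holland, Amsterdam (1991).
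\bibitem{C} A.P.~Calder\'on, ``Commutators of singular integral operators'', Proc.\ Nat.\ Acad.\ Sci.\ USA \textbf{53}, 1092--1099 (1965).
\bibitem{CSZ} M.~Caspers, F.~Sukochev and D.~Zanin, ``Weak type operator Lipschitz and commutator estimates for commuting tuples'', Ann.\ Inst.\ Fourier \textbf{68}, 1643--1669 (2018).
\bibitem{DS} G.~David and S.~Semmes, \textit{Singular Integrals and Rectifiable Sets in $\R^n$}, Ast\'erisque \textbf{193} (1991).
\bibitem{D} J.R.~Dorronsoro, ``A characterization of potential spaces'', Proc.\ Amer.\ Math.\ Soc.\ \textbf{95}, 21--31 (1985).
\bibitem{HW} A.J.~Hoffman and H.W.~Wielandt, ``The variation of the spectrum of a normal matrix'', Duke Math.\ J.\ \textbf{20}, 37--39 (1953).
\bibitem{H} J.A.R.~Holbrook, ``Spectral variation of normal matrices'', Linear Algebra Appl.\ \textbf{174}, 131--144 (1992).
\bibitem{M} L.~Mirsky, ``Symmetric gauge functions and unitarily invariant norms'', Quart.\ J.\ Math.\ Oxford (2) \textbf{11}, 50--59 (1960).
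\bibitem{PS} R.T.~Powers and E.~St{\o}rmer, ``Free states of the canonical anticommutation relations'', Comm.\ Math.\ Phys.\ \textbf{16}, 1--33 (1970).
\bibitem{S} V.S.~Sunder, ``Distance between normal operators'', Proc.\ Amer.\ Math.\ Soc.\ \textbf{84}, 483--484 (1982).
\bibitem{T} Q.~Tang, ``A truncated singular-value bound for spectral variation of normal matrices'', eprint arXiv:2609.09177 (2026).
\end{thebibliography}
\end{document}
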